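\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\arccot}{arccot}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{{\bf Existence of non-convex figures of equilibrium\\ with the topology of a ball}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A figure of equilibrium is a homogeneous self-gravitating liquid body in rigid rotation. Non-convex figures with the topology of a ball have been observed numerically since 1981. We prove that they exist. Our figures have analytic boundary and as many concentric ridges as desired. They lie on the axisymmetric branches of high degree that bifurcate from the Maclaurin spheroids, and we determine asymptotically where each of these branches loses convexity. We also obtain non-convex uniformly rotating polytropic stars. The proof is a fixed point argument around an explicit approximate solution and needs no computer assistance.
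\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The equations}

We study a liquid of density one that fills a bounded domain $B\subset\R^3$, is held together by its own gravity, and turns rigidly about the $x_3$-axis with angular velocity $\sqrt\lambda$. We choose units in which the gravitational potential of a density $\rho$ is
\[
V[\rho](x)=\frac1{4\pi}\int_{\R^3}\frac{\rho(y)}{|x-y|}\,dy,
\]
and we write $r=(x_1^2+x_2^2)^{1/2}$. In the rotating frame the liquid is at rest. The Euler--Poisson equations then say that the pressure satisfies $\nabla p=\nabla(V[\one_B]+\lambda r^2/2)$ in $B$ and vanishes on $\pa B$. Thus $B$ has to solve, for some constant $c$, the free boundary problem
\begin{equation}\label{eq:main}
p:=V[\one_B]+\frac\lambda2r^2-c=0\qquad\text{on }\pa B .
\end{equation}
The solutions are called \emph{figures of equilibrium}. If $0<\lambda<\frac12$, then $-\Delta p=1-2\lambda>0$ in $B$, so the pressure is positive there. We call a set or a function \emph{symmetric} if it is invariant under rotations about the $x_3$-axis and under $x_3\mapsto-x_3$.

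For a polytropic gas with pressure $\frac{\gamma-1}{\gamma}\rho^\gamma$, $\gamma>1$, the corresponding problem is to find a continuous, compactly supported $\rho\ge0$ such that
\begin{equation}\label{eq:gas}
\rho^{\gamma-1}=V[\rho]+\frac\lambda2r^2-c\qquad\text{in }\{\rho>0\}.
\end{equation}

\subsection{Historical background}

Problem \eqref{eq:main} goes back to Newton's discussion of the shape of the Earth. Maclaurin showed in 1742 that each oblate spheroid
\[
E_\eps=\Big\{\frac{r^2}{1+\eps^2}+\frac{x_3^2}{\eps^2}<1\Big\},\qquad\eps>0,
\]
is a solution for a suitable $\lambda$, and Jacobi found triaxial ellipsoids in 1834; see \cite{Cha}. Poincar\'e \cite{Poi} diagonalized the linearized problem and found infinitely many bifurcation points on both families. Among them there is, for each even $n\ge4$, a spheroid $E_{\eps_n}$ whose critical mode is the zonal harmonic of degree $n$. Lyapunov \cite{Lya} gave a rigorous construction of the figures that differ little from the ellipsoids. At small amplitude these are convex, because the ellipsoids have positive curvature. The other classical solutions are thin rings \cite{Poi,Dys} and systems of distant bodies, which fail to be convex for topological reasons. Lichtenstein's book \cite{Lic} gives a rigorous account of this theory.

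Computations show a much wider range of shapes. Bardeen \cite{Bar} suggested that the branch $n=4$ leads to the rings. Eriguchi--Sugimoto \cite{ES} confirmed this numerically: the body develops a dimple at each pole, and the two dimples eventually meet. Eriguchi--Hachisu--Sugimoto \cite{EHS} computed dumbbells, and Ansorg--Kleinw\"achter--Meinel \cite{AKM} followed several higher axisymmetric branches, along which the body develops concentric grooves. To our knowledge there has been no proof that any of these branches loses convexity, nor that a non-convex solution of \eqref{eq:main} homeomorphic to a ball exists at all.

For gases, rotating stars have been constructed by variational methods (Auchmuty--Beals \cite{AB}, Li \cite{Li}), by perturbing a star at rest (Jang--Makino \cite{JM}) and, for certain differential rotation laws, by global continuation (Strauss--Wu \cite{SW}). McCann \cite{McC} constructed uniformly rotating binary stars. We know of no earlier proof that \eqref{eq:gas} has a solution whose support is a non-convex topological ball.

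\subsection{Fixed points around approximate solutions}

The planar version of \eqref{eq:main} is the equation for uniformly rotating vortex patches, or V-states. Hassainia--Masmoudi--Wheeler \cite{HMW} continued globally the branches that leave the disk. Castro-L\'opez--G\'omez-Serrano \cite{CG} proved that a non-convex V-state exists, and Huang--Tong--Zheng \cite{HTZ} recently constructed V-states with right-angle corners.

Our strategy is taken from \cite{CG}. One starts from an explicit approximate solution which is already non-convex. One bounds the inverse of the linearized operator, which is the identity plus a compact part too large for a Neumann series. A contraction then gives a true solution, close enough that non-convexity can be checked at finitely many points. In \cite{CG} the bounds are certified by computer. Here they come from estimates that are uniform in the degree $n$. We also use Poincar\'e's diagonalization, the Lyapunov--Schmidt reduction and, as in \cite{HMW,CG}, the analyticity theorem of Kinderlehrer--Nirenberg--Spruck \cite{KNS}.

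\subsection{Main theorem, sketch of the proof and organization of the paper}

\begin{theorem}\label{thm:main}
For every integer $k\ge2$ there is a symmetric figure of equilibrium $B$, with $0<\lambda<\frac12$, which is homeomorphic to a ball, has real-analytic boundary, and meets some horizontal plane in a set with at least $k$ connected components. In particular, $B$ is not convex.
\end{theorem}

This follows from a description of the axisymmetric branches. Let $J_0$ be the Bessel function of order zero, and let $a_*:=1/\max_{x\ge0}J_0''(x)\approx2.38$.

\begin{theorem}\label{thm:branch}
For every sufficiently large even $n$ there are a compact connected set
\[
\mathcal C_n\subset\big[\tfrac1{4n},\tfrac2n\big]\times\big[-n^{-10/3},n^{-10/3}\big],
\]
which projects onto the second factor, and a continuous family $B_{\eps,s}$, $(\eps,s)\in\mathcal C_n$, of symmetric figures of equilibrium with $0<\lambda<\frac12$. Each is homeomorphic to a ball and has analytic boundary. The only point of $\mathcal C_n$ with $s=0$ is $(\eps_n,0)$, and $B_{\eps_n,0}=E_{\eps_n}$. In terms of the rescaled amplitude
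\begin{equation}\label{eq:a}
a:=\frac{n^{5/2}s}{\sqrt{2\pi}\,\eps},
\end{equation}
the following holds.
\begin{enumerate}
\item For every $k\ge2$ there is $A_k$ such that, if $n$ is large enough and $|a|\ge A_k$, the plane $x_3=\eps$ meets $B_{\eps,s}$ in a set with at least $k$ components.
\item For every $\kappa>0$, if $n$ is large enough, $B_{\eps,s}$ is convex when $-2+\kappa\le a\le a_*-\kappa$, and it is not convex when $a\le-2-\kappa$ or $a\ge a_*+\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:branch}]
The family is constructed in Theorem \ref{thm:fixed} and Proposition \ref{prop:continuum}. Analyticity is Proposition \ref{prop:reg}, and items 1 and 2 are Propositions \ref{prop:slice} and \ref{prop:threshold}. At $s=n^{-10/3}$ we have $a\ge n^{1/6}/(2\sqrt{2\pi})$, which exceeds $A_k$ for large $n$. This gives Theorem \ref{thm:main}.
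\end{proof}

The construction is stable enough to allow for some compressibility.

\begin{corollary}\label{cor:gas}
For every $k\ge2$ there is $\gamma_k$ such that, for all $\gamma\ge\gamma_k$, equation \eqref{eq:gas} has a symmetric solution with $\lambda>0$ for which $\{\rho>0\}$ is homeomorphic to a ball, has $C^1$ boundary, and meets some horizontal plane in a set with at least $k$ components.
\end{corollary}

These results concern large $n$. We make no claim about the branch $n=4$ or about the transition to rings.

Let us explain why the construction is possible. The approximate solution is a flat spheroid, of thickness $\eps\sim1/n$, to which we add a layer with mass distribution $sY_n$, where $Y_n$ is the $L^2$-normalized zonal harmonic. The spheroid is most sensitive at its sharp rim, where the relative size of this perturbation is $n^3|s|$. On the other hand, $Y_n$ focuses at the poles, where it is $n^{1/2}$ times larger than at the rim, and the relative change of curvature there is $n^{7/2}|s|$. In the range $n^{-7/2}\ll|s|\ll n^{-3}$ the approximate solution is therefore strongly non-convex while the problem is still weakly nonlinear.

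This leaves a margin of $n^{1/2}$, but the inverse of the linearized operator loses a factor $n$ in $L^2$. We recover this factor by showing that the nonlinear terms are concentrated in a band of width $1/n$ around the rim. In norms that record this fact, the inverse loses only $\log^2n$.

Section \ref{sec:prelim} introduces coordinates in which the rim causes no degeneracy of the Green function, together with the weighted norms. In Section \ref{sec:fixed} we invert the linear operator and solve the equation, using nonlinear estimates that are proved in Section \ref{sec:nonlinear}. Section \ref{sec:geometry} treats regularity, convexity and Corollary \ref{cor:gas}. Appendix \ref{sec:app} contains two auxiliary lemmas.

\section{Preliminaries}\label{sec:prelim}

From now on $n$ is a large even integer and, unless stated otherwise, $\frac1{4n}\le\eps\le\frac2n$. Positive constants $C$ and $c$ do not depend on $n$, on $\eps$, or on the functions involved.

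\subsection{Spheroidal coordinates}

For $\xi\in\R$ and $\sigma\in\Sp$ we put
\[
\Phi(\xi,\sigma):=\big(\sqrt{1+\xi^2}\,\sigma_1,\sqrt{1+\xi^2}\,\sigma_2,\xi\sigma_3\big),\qquad t:=\sigma_3 .
\]
The map $\Phi$ sends $\{0\}\times\Sp$ onto the closed unit disk of the plane $x_3=0$. It is an analytic diffeomorphism of $(0,\infty)\times\Sp$ onto the complement of that disk, with volume element $(\xi^2+t^2)\,d\xi\,d\sigma$. In these coordinates $E_\eps=\{0\le\xi<\eps\}$. We identify a symmetric function with its pull-back by $\Phi$, which depends only on $|\xi|$ and $|t|$. On such functions
\begin{equation}\label{eq:lap}
(\xi^2+t^2)\Delta=\mathcal E:=\pa_\xi(1+\xi^2)\pa_\xi+\Delta_{\Sp}.
\end{equation}
For a second point $\sigma'\in\Sp$ we write $t'=\sigma_3'$ and $d=|\sigma-\sigma'|$.

\begin{lemma}\label{lem:green}
There is a kernel $G(\xi,\sigma;\xi',\sigma')$ on $\xi,\xi'\ge0$, smooth off the diagonal, symmetric in the two points and invariant under the action of $O(3)$ on $(\sigma,\sigma')$, such that
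\begin{equation}\label{eq:rep}
V[\rho](\xi,\sigma)=\int_{\Sp}\int_0^\infty G(\xi,\sigma;\xi',\sigma')\rho(\xi',\sigma')(\xi'^2+t'^2)\,d\xi'd\sigma'
\end{equation}
for every bounded symmetric $\rho$ with compact support. For $\xi,\xi'\in[0,1]$,
\begin{equation}\label{eq:G}
0<G\le\frac Cd,\qquad|\pa_\xi G|+|\pa_{\xi'}G|\le\frac C{d^2+(\xi-\xi')^2}.
\end{equation}
\end{lemma}

\begin{proof}
Give $M=\R\times\Sp$ the smooth complete metric $d\xi^2+(1+\xi^2)g_{\Sp}$, known in relativity as the Ellis wormhole. Then $\mathcal E=(1+\xi^2)\Delta_M$, and the volume form is $(1+\xi^2)\,d\xi\,d\sigma$. The functions $\frac\pi2\mp\arctan\xi$ are positive and harmonic on $M$, and tend to zero as $\xi\to\pm\infty$. Hence $M$ has a minimal positive Green function $G_M$, which tends to zero at both ends. It inverts $-\mathcal E$ with respect to $d\xi\,d\sigma$. On a fixed compact set it satisfies the standard bounds $G_M\le C\operatorname{dist}^{-1}$ and $|\nabla G_M|\le C\operatorname{dist}^{-2}$; see \cite{GW}. Therefore
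\[
G(\xi,\sigma;\xi',\sigma'):=G_M(\xi,\sigma;\xi',\sigma')+G_M(\xi,\sigma;-\xi',\sigma')
\]
satisfies \eqref{eq:G}. If $\rho$ is smooth, $V[\rho]\circ\Phi$ is smooth on $M$, tends to zero at both ends, and solves $-\mathcal EV=(\xi^2+t^2)\rho$. The maximum principle gives \eqref{eq:rep}. The general case follows by mollification and dominated convergence.
\end{proof}

Let $q_1(\xi):=1-\xi\arccot\xi$. In these coordinates Maclaurin's theorem \cite{Cha} says that $E_\eps$ solves \eqref{eq:main} with
\[
\lambda=\lambda_\eps:=\tfrac12\big(1-(1+3\eps^2)q_1(\eps)\big)=\tfrac\pi4\eps+O(\eps^2)
\]
and a constant $c_\eps$ that depends continuously on $\eps$. The function $p_\eps:=V[\one_{E_\eps}]+\lambda_\eps r^2/2-c_\eps\in C^1(\R^3)$ is given inside the spheroid by
\begin{equation}\label{eq:peps}
p_\eps=\tfrac12q_1(\eps)(\eps^2-\xi^2)(\eps^2+t^2),\qquad0\le\xi\le\eps .
\end{equation}
For large $n$ we have $0<\lambda_\eps<\frac12$ and $\frac12\le q_1(\eps)\le1$.

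\begin{lemma}\label{lem:mac}
For $0\le\xi\le2\eps$ we have $|\pa_\xi p_\eps+q_1(\eps)\xi(\eps^2+t^2)|\le C(\xi-\eps)_+(\eps^2+t^2)$.
\end{lemma}

\begin{proof}
For $\xi\le\eps$ this is \eqref{eq:peps}. Both $(\xi^2+t^2)\one_{E_\eps}$ and $r^2=(1+\xi^2)(1-t^2)$ contain only spherical harmonics of degrees $0$ and $2$. By \eqref{eq:rep} and the invariance of $G$, it follows that $p_\eps=b_0(\xi)+b_1(\xi)t^2$. Since $\Delta_{\Sp}t^2=2-6t^2$, for $\xi>\eps$ we get
\[
((1+\xi^2)b_1')'=6b_1+2\lambda_\eps,\qquad((1+\xi^2)b_0')'=-2b_1+2\lambda_\eps\xi^2 .
\]
At $\xi=\eps$ we have $b_0=b_1=0$, $b_1'=O(\eps)$ and $b_0'=O(\eps^3)$. On $[\eps,2\eps]$ the first equation gives $|b_1|\le C\eps^2$ and $|b_1''|\le C$, and then the second gives $|b_0''|\le C\eps^2$. Thus $|\pa_\xi^2p_\eps|\le C(\eps^2+t^2)$ there, and we integrate from $\eps$.
\end{proof}

\subsection{Functional spaces}

Let $X$ be the space of continuous functions on $\Sp$ that depend only on $|t|$. We use two weights and two norms on it:
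\[
w:=\Big(\frac1n+\sqrt{1-t^2}\Big)^{-1/2},\qquad m:=\frac1{1+n|t|},\qquad\|f\|_X:=\sup\frac{|f|}w,\qquad\|f\|_Z:=\sup\frac{|f|}{mw}.
\]
The weight $w$ describes the focusing at the poles, and $m$ describes concentration at the rim. Note that $2^{-1/2}\le w\le n^{1/2}$ and $\frac1{2n}\le m\le1$. Considering separately $|t|\le\frac12$, where $w\le C$, and $|t|\ge\frac12$, where $m\le2/n$, we find
\begin{equation}\label{eq:weights}
n^{-3}w\le C\,\frac mn\,(\eps^2+t^2),\qquad c\Big(m+\frac wn\Big)\le mw\le C\Big(m+\frac wn\Big).
\end{equation}
For $0<\delta\le\delta_n:=n^{-1/4}$ we set
\[
X^\delta:=\{f\in X:\|f\|_X\le\delta n^{-3}\},\qquad\Lambda:=\log(n/\delta).
\]
In this range $\delta\Lambda^4\le Cn^{-1/4}\log^4n$.

Let $Y_\ell:=\sqrt{(2\ell+1)/4\pi}\,P_\ell(t)$, where $P_\ell$ is the Legendre polynomial, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\Sp)$. The $Y_\ell$ with $\ell$ even form an orthonormal basis of the closure of $X$ in $L^2$. By Lemma \ref{lem:leg} there is a constant $C_0\ge1$ with $\|Y_n\|_X\le C_0$.

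\subsection{Equation for the perturbation}

The unknown is the mass added to $E_\eps$ along each coordinate line. Given $f\in X^\delta$, we define $H=H_f\in X$ and the body $B_f$ by
\begin{equation}\label{eq:H}
\int_\eps^{H(\sigma)}(\xi^2+t^2)\,d\xi=f(\sigma),\qquad B_f:=\{0\le\xi<H(\sigma)\}.
\end{equation}
The integrand is at least $(\eps^2+t^2)/4$ when $\xi\ge\eps/2$. So \eqref{eq:weights} shows that $H$ is well defined for large $n$, and that
\begin{equation}\label{eq:h}
\frac\eps2<H<2\eps,\qquad|H-\eps|\le\frac{4|f|}{\eps^2+t^2}\le C\delta\,\frac mn .
\end{equation}
Stretching the variable $\xi$ in $\{\xi\ge\eps/4\}$ gives a homeomorphism of $E_\eps$ onto $B_f$. We keep the constants $\lambda_\eps$ and $c_\eps$, and put
\begin{equation}\label{eq:F}
p:=p_\eps+V[\one_{B_f}-\one_{E_\eps}],\qquad F(\eps,f)(\sigma):=p(H(\sigma),\sigma).
\end{equation}
Then $p\in C^1(\R^3)$, the map $F$ is continuous with values in $X$, and $B_f$ solves \eqref{eq:main} if $F(\eps,f)=0$.

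\begin{definition}
Let $D_1:=1/(\eps q_1(\eps))$, so that $D_1\le8n$. We define
\[
\mathcal Kf(\sigma):=\int_{\Sp}G(\eps,\sigma;\eps,\sigma')f(\sigma')\,d\sigma',\qquad L:=I-D_1\mathcal K,\qquad N[f]:=D_1F(\eps,f)+Lf .
\]
\end{definition}

We have $N[0]=0$, and the equation to be solved is
\begin{equation}\label{eq:LN}
Lf=N[f].
\end{equation}

\section{Solving the fixed point equation}\label{sec:fixed}

The goal of this section is to correct the approximate solution $sY_n$. The following theorem is proved in Section \ref{sec:prooffixed}.

\begin{theorem}\label{thm:fixed}
For large even $n$ there are an interval $I_n=[\eps^-,\eps^+]\subset[\frac1{4n},\frac2n]$ and continuous maps $f:R_n\to X^{\delta_n}$ and $\Theta:R_n\to\R$, where $R_n:=I_n\times[-n^{-10/3},n^{-10/3}]$, such that:
\begin{enumerate}
\item $f(\eps,0)=0$, and $\|f(\eps,s)-sY_n\|_X\le Cn^3s^2\log^4(1/|s|)$ for $s\ne0$.
\item $F(\eps,f(\eps,s))=0$ whenever $\Theta(\eps,s)=0$.
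\item $\Theta(\eps^-,s)\le-\frac14$ and $\Theta(\eps^+,s)\ge\frac14$. The only zero of $\Theta(\cdot,0)$ is $\eps_n$.
\end{enumerate}
\end{theorem}

\subsection{Inverting the linear operator}

Separation of variables in $\mathcal E$ leads to the equation $((1+\xi^2)y')'=\ell(\ell+1)y$. Its decaying solution is given by Heine's integral for the Legendre function of the second kind \cite[Chapter 15]{WW}:
\[
q_\ell(\xi)=\int_0^\infty\big(\xi+\sqrt{1+\xi^2}\cosh\tau\big)^{-\ell-1}d\tau .
\]
In particular $q_0=\arccot\xi$, and $q_1$ is the function defined above. For even $\ell$, let $\varphi_\ell$ be the even solution with $\varphi_\ell(0)=1$, which is positive. Let also $\varphi_1(\xi)=\xi$. We put
\[
\alpha_\ell:=(1+\xi^2)\frac{\varphi_\ell'}{\varphi_\ell},\qquad\beta_\ell:=-(1+\xi^2)\frac{q_\ell'}{q_\ell},\qquad D_\ell:=\alpha_\ell+\beta_\ell,
\]
all evaluated at $\xi=\eps$. Since $q_1-\xi q_1'=1/(1+\xi^2)$, this agrees with the earlier definition of $D_1$.

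For even $\ell$, consider the function on $M$ equal to $Y_\ell\,\varphi_\ell(\xi)/\varphi_\ell(\eps)$ for $|\xi|\le\eps$ and to $Y_\ell\,q_\ell(|\xi|)/q_\ell(\eps)$ for $|\xi|\ge\eps$. It decays at both ends, and $-\mathcal E$ maps it to the measure with density $D_\ell Y_\ell$ on the two spheres $\xi=\pm\eps$. Hence
\begin{equation}\label{eq:eig}
\mathcal KY_\ell=\frac1{D_\ell}Y_\ell,\qquad LY_\ell=\frac{D_\ell-D_1}{D_\ell}Y_\ell\qquad(\ell\text{ even}).
\end{equation}

\begin{lemma}\label{lem:gap}
For large even $n$, the function $D_n-D_1$ has exactly one zero $\eps_n$ in $(0,\infty)$. It lies in an interval $I_n=[\eps^-,\eps^+]\subset[\frac1{4n},\frac2n]$ such that $D_n-D_1=\pm\frac12$ at $\eps^\pm$ and, for all $\eps\in I_n$ and all even $\ell$,
\[
|D_n-D_1|\le\tfrac12,\qquad D_\ell\ge\tfrac12(\ell+1),\qquad|D_\ell-D_1|\ge\tfrac12|\ell-n| .
\]
\end{lemma}

\begin{proof}
In this proof $\eps>0$ is arbitrary. The logarithmic derivative in $\xi$ of $\xi+\sqrt{1+\xi^2}\cosh\tau$ lies in $(0,1]$ for $\xi\ge0$. So $0<-q_\ell'/q_\ell\le\ell+1$, and $q_\ell(\xi)\ge q_\ell(\eps)e^{-(\ell+1)(\xi-\eps)}$ for $\xi\ge\eps$. Let $j>\ell$ and $j\ge2$. Integrating the derivative of $(1+\xi^2)(q_j'q_\ell-q_\ell'q_j)$ over $(\eps,\infty)$, we obtain
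\[
\beta_j-\beta_\ell=(j-\ell)(j+\ell+1)\int_\eps^\infty\frac{q_j(\xi)q_\ell(\xi)}{q_j(\eps)q_\ell(\eps)}\,d\xi\ge(j-\ell)\frac{j+\ell+1}{j+\ell+2}\ge\frac34(j-\ell).
\]
If $j$ and $\ell$ are even, the same computation with $\varphi_j,\varphi_\ell$ on $(0,\eps)$ gives $\alpha_j\ge\alpha_\ell$. Since $D_0=1/\arccot\eps\ge2/\pi$, we conclude that
\begin{equation}\label{eq:gap}
D_j-D_\ell\ge\tfrac34(j-\ell),\qquad D_\ell\ge\tfrac2\pi+\tfrac34\ell\qquad(j>\ell\text{ even}).
\end{equation}

As functions of $\eps$, $\alpha_\ell$ and $\beta_\ell$ solve the Riccati equations
\[
\alpha_\ell'=\ell(\ell+1)-\frac{\alpha_\ell^2}{1+\eps^2},\qquad\beta_\ell'=\frac{\beta_\ell^2}{1+\eps^2}-\ell(\ell+1).
\]
Thus $(1+\eps^2)D_\ell'=D_\ell(2\beta_\ell-D_\ell)$. At a zero of $D_n-D_1$, its derivative equals $2D_1(\beta_n-\beta_1)/(1+\eps^2)>0$. So there is at most one zero.

We also have $\alpha_n\le n(n+1)\eps$ and $\beta_n\le(n+1)(1+\eps^2)$. At $\eps=\frac1{4n}$ this gives $D_n\le2n$, while $D_1\ge4n$. At $\eps=\frac2n$ we have $D_n\ge\frac34n$ and, for large $n$, $D_1\le\frac23n$. Hence there is a zero $\eps_n$ between these two values. Let $I_n$ be the closure of the component of $\{|D_n-D_1|<\frac12\}$ that contains $\eps_n$. The remaining claims follow from \eqref{eq:gap}, because $\frac34|\ell-n|-\frac12\ge\frac12|\ell-n|$ when $|\ell-n|\ge2$.
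\end{proof}

The operator $D_1\mathcal K$ has an eigenvalue of order $n$, so its Neumann series diverges. We keep the first two terms of that series and sum the rest using \eqref{eq:eig}.

\begin{proposition}\label{prop:inverse}
For $\eps\in I_n$ there is a linear operator $T$ on $X$, continuous in $\eps$ in the operator norm, such that
\[
LTg=g-\langle g,Y_n\rangle Y_n,\qquad\|Tg\|_X\le C\log^2n\,\|g\|_Z .
\]
Moreover, for every $\ell$,
\begin{equation}\label{eq:coef}
|\langle g,Y_\ell\rangle|\le C\,\frac{\log n}n\,\|g\|_Z .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:leg}, $|\langle g,Y_\ell\rangle|\le C\|g\|_Z\int_{-1}^1m\,(1-t^2)^{-1/2}dt$. This gives \eqref{eq:coef}. Define
\[
Tg:=g+D_1\mathcal Kg+\sum_{\ell\text{ even}}\tau_\ell\langle g,Y_\ell\rangle Y_\ell,\qquad\tau_n:=-1-\frac{D_1}{D_n},\qquad\tau_\ell:=\frac{D_1^2}{D_\ell(D_\ell-D_1)}\quad(\ell\ne n).
\]
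The first term satisfies $\|g\|_X\le\|g\|_Z$. By \eqref{eq:G} and Lemma \ref{lem:weights},
\[
|D_1\mathcal Kg|\le Cn\|g\|_Z\int_{\Sp}\frac{m(\sigma')w(\sigma')}d\,d\sigma'\le C\log^2n\,\|g\|_Z,
\]
and $w$ is bounded below. For the series, Lemmas \ref{lem:gap} and \ref{lem:leg} give
\[
\sum_{\ell\text{ even}}|\tau_\ell|\,\|Y_\ell\|_X\le C+C\sum_{\ell\ne n}\frac{n^2(1+\ell/n)^{1/2}}{(\ell+1)|\ell-n|}\le Cn\log n .
\]
Together with \eqref{eq:coef}, this proves the bound on $T$. The series converges uniformly in $\eps\in I_n$, and $\mathcal K$ is continuous in $\eps$ by \eqref{eq:G}, so $T$ is continuous in $\eps$.

Finally, $\mathcal K$ is symmetric. By \eqref{eq:eig}, we get $\langle Tg,Y_n\rangle=0$ and $\langle Tg,Y_\ell\rangle=\frac{D_\ell}{D_\ell-D_1}\langle g,Y_\ell\rangle$ for even $\ell\ne n$. Hence $LTg$ and $g-\langle g,Y_n\rangle Y_n$ have the same coefficients.
\end{proof}

\subsection{Nonlinear terms}

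The next estimate is proved in Section \ref{sec:nonlinear}. Its point is the stronger norm on the left.

\begin{proposition}\label{prop:nonlinear}
If $0<\delta\le\delta_n$ and $f_0,f_1\in X^\delta$, then
\[
\|N[f_1]-N[f_0]\|_Z\le C\delta\Lambda^2\|f_1-f_0\|_X .
\]
\end{proposition}

\subsection{Existence of the fixed point}\label{sec:prooffixed}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
For $(\eps,s)\in R_n$ consider the map
\begin{equation}\label{eq:map}
f\longmapsto sY_n+TN[f]
\end{equation}
on $X^{\delta_n}$. By Propositions \ref{prop:inverse} and \ref{prop:nonlinear}, its Lipschitz constant is at most $Cn^{-1/4}\log^4n\le\frac14$. Also $\|sY_n\|_X\le C_0n^{-10/3}\le\frac12\delta_nn^{-3}$. So \eqref{eq:map} is a contraction of $X^{\delta_n}$ into itself. Its fixed point $f=f(\eps,s)$ is continuous in $(\eps,s)$ and satisfies $\|f\|_X\le2C_0|s|$.

For $s\neq0$ we apply Proposition \ref{prop:nonlinear} again, now with $\delta=2C_0n^3|s|$, and find
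\begin{equation}\label{eq:Nf}
\|N[f]\|_Z\le Cn^3s^2\log^2(1/|s|).
\end{equation}
Since $\log n\le\log(1/|s|)$, this proves item 1. Next, define
\begin{equation}\label{eq:Theta}
\Theta(\eps,s):=D_n-D_1-\frac{D_n}s\langle N[f],Y_n\rangle,\qquad\Theta(\eps,0):=D_n-D_1 .
\end{equation}
Applying $L$ to $f=sY_n+TN[f]$ gives
\[
Lf-N[f]=\frac s{D_n}\,\Theta(\eps,s)\,Y_n,
\]
which proves item 2. Since $D_n\le Cn$, \eqref{eq:coef} and \eqref{eq:Nf} yield
\[
|\Theta(\eps,s)-\Theta(\eps,0)|\le Cn^3|s|\log^3(1/|s|)\le Cn^{-1/3}\log^3n\le\tfrac14 .
\]
So $\Theta$ is continuous also at $s=0$, and item 3 follows from Lemma \ref{lem:gap}.
\end{proof}

\subsection{The branch of figures}

\begin{proposition}\label{prop:continuum}
The zero set of $\Theta$ contains a compact connected set $\mathcal C_n$ that projects onto $[-n^{-10/3},n^{-10/3}]$ and meets $\{s=0\}$ only at $(\eps_n,0)$. For $(\eps,s)\in\mathcal C_n$, the body $B_{\eps,s}:=B_{f(\eps,s)}$ is a symmetric figure of equilibrium with $\lambda=\lambda_\eps$, and it is homeomorphic to a ball.
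\end{proposition}

\begin{proof}
By item 3 of Theorem \ref{thm:fixed}, $\Theta(\cdot,s)$ has Brouwer degree one on $I_n$ for every $s$. By the Leray--Schauder continuation principle \cite{LS}, some component of its zero set joins the sides $s=\pm n^{-10/3}$ of $R_n$. The other claims follow from items 2 and 3 and from Section \ref{sec:prelim}.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}

Throughout this section $0<\delta\le\delta_n$ and $d_0:=\delta n^{-3}$, so that $\log(1/d_0)\le3\Lambda$.

\subsection{Estimates of the pressure}

\begin{lemma}\label{lem:pressure}
Let $f\in X^\delta$ and let $p$ be given by \eqref{eq:F}. For $0\le\xi\le2\eps$,
\begin{equation}\label{eq:dp}
\big|\pa_\xi p+q_1(\eps)\,\xi\,(\eps^2+t^2)\big|\le C(\eps^2+t^2)\Big((\xi-\eps)_++\delta\Lambda\,\frac mn\Big).
\end{equation}
Moreover, for $0\le\xi\le H(\sigma)$,
\begin{equation}\label{eq:pos}
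p(\xi,\sigma)-p(H(\sigma),\sigma)\ge c\,n^{-3}(H(\sigma)-\xi).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:rep}, \eqref{eq:G} and \eqref{eq:H},
\[
|\pa_\xi(p-p_\eps)|\le C\int_{\Sp}\Big|\int_\eps^{H(\sigma')}\frac{\xi'^2+t'^2}{d^2+(\xi-\xi')^2}\,d\xi'\Big|\,d\sigma'\le C\int_{\Sp}\min\Big\{\frac1d,\frac{|f(\sigma')|}{d^2}\Big\}\,d\sigma' .
\]
The region $d\le d_0$ contributes at most $Cd_0\le C\delta n^{-3}w$. By Lemma \ref{lem:weights}, the region $d>d_0$ contributes at most $C\delta\Lambda n^{-3}w$. Now \eqref{eq:dp} follows from \eqref{eq:weights} and Lemma \ref{lem:mac}.

If $\xi\le H$, then $(\xi-\eps)_+\le C\delta/n$ by \eqref{eq:h}. Integrating \eqref{eq:dp} from $\xi$ to $H$, we get
\[
p(\xi,\sigma)-p(H,\sigma)\ge(\eps^2+t^2)(H-\xi)\Big(q_1(\eps)\frac{H+\xi}2-\frac{C\delta\Lambda}n\Big).
\]
Since $H\ge\frac1{8n}$ and $\delta\Lambda$ is small, this gives \eqref{eq:pos}.
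\end{proof}

\subsection{Lipschitz estimates}

\begin{proof}[Proof of Proposition \ref{prop:nonlinear}]
Let $g=f_1-f_0$. For $\tau\in[0,1]$, let $H_\tau$ and $p^\tau$ correspond to $f_\tau=f_0+\tau g\in X^\delta$. From \eqref{eq:H} and \eqref{eq:rep},
\[
\pa_\tau H_\tau=\frac g{H_\tau^2+t^2},\qquad\pa_\tau p^\tau(\xi,\sigma)=\int_{\Sp}G(\xi,\sigma;H_\tau(\sigma'),\sigma')g(\sigma')\,d\sigma' .
\]
The last integral is continuous in $(\xi,\tau)$ because $G\le C/d$. So is $\pa_\xi p^\tau$, because $\tau\mapsto\one_{B_{f_\tau}}$ is continuous in $L^4$. We may therefore use the chain rule. Dropping the index $\tau$ on the right-hand sides, we obtain $\pa_\tau N[f_\tau]=D_1(S_1+S_2)$, where
\begin{align*}
S_1&=\Big(\frac{\pa_\xi p(H,\sigma)}{H^2+t^2}+\eps q_1(\eps)\Big)g(\sigma),\\
S_2&=\int_{\Sp}\big[G(H(\sigma),\sigma;H(\sigma'),\sigma')-G(\eps,\sigma;\eps,\sigma')\big]g(\sigma')\,d\sigma' .
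\end{align*}

\textbf{Bound for $S_1$.} By \eqref{eq:dp} at $\xi=H$ and by \eqref{eq:h}, the factor in front of $g$ equals
\[
q_1(\eps)\Big(\eps-H\frac{\eps^2+t^2}{H^2+t^2}\Big)+O\Big(\delta\Lambda\frac mn\Big)=q_1(\eps)(H-\eps)\frac{\eps H-t^2}{H^2+t^2}+O\Big(\delta\Lambda\frac mn\Big)=O\Big(\delta\Lambda\frac mn\Big).
\]
Hence $|S_1|\le C\delta\Lambda n^{-1}mw\|g\|_X$.

\textbf{Bound for $S_2$.} By \eqref{eq:G}, the mean value theorem and \eqref{eq:h}, the bracket is bounded by
\[
C\min\Big\{\frac1d,\ \frac\delta n\,\frac{m(\sigma)+m(\sigma')}{d^2}\Big\}.
\]
We use the first bound for $d\le d_0$, where also $|g|\le n^{1/2}\|g\|_X$. We use the second for $d>d_0$, together with Lemma \ref{lem:weights}. This gives
\[
|S_2|\le C\Big(\delta n^{-5/2}+\frac\delta n\Lambda\,mw+\frac\delta n\Lambda\log n\;mw\Big)\|g\|_X\le C\delta\Lambda^2n^{-1}mw\,\|g\|_X,
\]
since $mw\ge c/n$ and $\log n\le\Lambda$.

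We multiply both bounds by $D_1\le8n$ and integrate in $\tau$.
\end{proof}

\section{Regularity and non-convexity of the figures}\label{sec:geometry}

\subsection{Uniform regularity and analyticity}

We need the following case of \cite[Theorem 3.1$'$]{KNS}. Suppose that a $C^2$ hypersurface $\Gamma$ divides an open set into two parts. Let $p$ be a $C^1$ function which is $C^2$ up to $\Gamma$ from each side, and has constant Laplacian on each side. If $p=0$ and $\nabla p\ne0$ on $\Gamma$, then $\Gamma$ is analytic.

\begin{proposition}\label{prop:reg}
Let $f\in X^{\delta_n}$ satisfy $F(\eps,f)=0$. Then $\nabla p\ne0$ on $\pa B_f$, the surface $\pa B_f$ is analytic, and $|\nabla^jH|\le C_jn^{j-1}$ for every $j\ge0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: rescaling.} Fix $\sigma_0\in\Sp$, with third coordinate $t_0$. Let $y'=(y_1,y_2)$ be $n$ times the normal coordinates at $\sigma_0$. Put $y_3=n\xi$ and $P=n^2p/(\eps^2+t_0^2)$. We work in the cylinder $|y'|<1$, $|y_3-n\eps|<c_1$, where $\eps^2+t^2$ is comparable to $\eps^2+t_0^2$.

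If $c_1$ is a small enough constant and $n$ is large, \eqref{eq:dp} gives $c\le-\pa_3P\le C$ in the cylinder. The function $P$ vanishes on the graph $y_3=nH$, and $|nH-n\eps|\le C\delta_n$. So $|P|\le C$, and the part of $B_f$ in the cylinder is $\{P>0\}$. By \eqref{eq:lap},
\[
n^{-2}\mathcal EP=\big(2\lambda_\eps-\one_{\{P>0\}}\big)\frac{\xi^2+t^2}{\eps^2+t_0^2}.
\]
In the variables $y$, the operator on the left is uniformly elliptic. Its coefficients and the fraction on the right are bounded in every $C^j$, uniformly in $n$ and $\sigma_0$. The interior estimates \cite[Theorem 9.11]{GT} bound $P$ in $W^{2,q}$ for all $q<\infty$, and hence in $C^{1,1/2}$, on a smaller cylinder.

\textbf{Step 2: partial hodograph transform.} Take $(y',P)$ as independent variables and write $y_3=\psi(y',P)$. On a fixed neighbourhood of the origin, $\psi$ is bounded in every $W^{2,q}$. It solves a uniformly elliptic equation
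\[
A^{ij}(y',\psi,\nabla\psi)\,\pa_{ij}\psi=b_\pm(y',\psi,\nabla\psi)\qquad\text{in }\{\pm P>0\},
\]
where $A^{ij}$ and $b_\pm$ are smooth with uniform bounds. The discontinuity now lies on the plane $P=0$, which is invariant under translations in $y'$.

Suppose that the $y'$-derivatives of $\psi$ of order at most $j$ are bounded in every $W^{2,q}$. Differentiate the equation $j$ times in $y'$, and take a difference quotient in $y'$. The result is a linear equation with the same H\"older continuous principal coefficients. By H\"older's inequality, its right-hand side is bounded in every $L^q$. The interior estimates then give the bounds of order $j+1$ on a smaller neighbourhood.

By induction, all $y'$-derivatives of $\psi$ are bounded in $C^{1,1/2}$. Since $nH=\psi(y',0)$, this proves $|\nabla^jH|\le C_jn^{j-1}$. The equation also shows that $\pa_P^2\psi$ is continuous up to $P=0$ from each side. So $p$ is $C^2$ up to $\pa B_f$ from each side, and the theorem quoted above applies.
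\end{proof}

\subsection{Non-convexity}

The next proof uses only item 1 of Theorem \ref{thm:fixed}. It therefore applies to every $(\eps,s)\in R_n$.

\begin{proposition}\label{prop:slice}
For every $k\ge2$ there is $A_k$ such that, for large $n$ and all $(\eps,s)\in R_n$ with $|a|\ge A_k$, the set $B_{f(\eps,s)}\cap\{x_3=\eps\}$ has at least $k$ components.
\end{proposition}

\begin{proof}
The plane $x_3=\eps$ is the union of the circles $t=\cos\theta$, $\xi=\eps/t$, for $0\le\theta<\pi/2$. Their radius $\sqrt{1+\eps^2/t^2}\,\sin\theta$ increases with $\theta$. By \eqref{eq:H}, such a circle lies in $B_f$ if
\begin{equation}\label{eq:test}
\int_\eps^{\eps/t}(\xi^2+t^2)\,d\xi<f,
\end{equation}
and it is disjoint from $B_f$ otherwise.

Fix $x>0$ and take $\theta=x/n$. Theorem \ref{thm:fixed} gives $|f-sY_n|\le C|s|n^{1/2}\cdot n^{-1/3}\log^4n$. Using Lemma \ref{lem:leg} and \eqref{eq:a}, we find that the two sides of \eqref{eq:test} are
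\[
\frac\eps{n^2}\Big(\frac{x^2}2+o(1)\Big)\qquad\text{and}\qquad\frac\eps{n^2}\,a\,\big(J_0(x)+o(1)\big).
\]
Here $o(1)\to0$ as $n\to\infty$, uniformly on $R_n$.

Choose $0<x_1<\dots<x_{2k}$ at which $J_0$ is nonzero with alternating signs. Let $A_k:=\max_ix_i^2/|J_0(x_i)|$, and suppose that $|a|\ge A_k$. For large $n$, inequality \eqref{eq:test} holds at the $k$ points where $aJ_0(x_i)>0$, and the strict opposite inequality holds at the others. So $B_f$ contains $k$ concentric circles of the plane, and any two of them are separated by a circle disjoint from $B_f$.
\end{proof}

\subsection{The threshold for convexity}

\begin{proposition}\label{prop:threshold}
Item 2 of Theorem \ref{thm:branch} holds.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:slice} we may assume that $|a|\le A_2$, so $|s|\le Cn^{-7/2}$. We restrict all functions to the meridian $\sigma=(\cos\vartheta,0,\sin\vartheta)$. In this proof primes denote derivatives in $\vartheta$.

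\textbf{Step 1: derivatives of the correction.} Let $u=f-sY_n$. Theorem \ref{thm:fixed} gives $\|u\|_\infty\le Cn^{-7/2}\log^4n$. Proposition \ref{prop:reg}, \eqref{eq:H} and Lemma \ref{lem:leg} give $\|u^{(40)}\|_\infty\le Cn^{39}$. From the Landau--Kolmogorov inequality $\|u^{(j)}\|_\infty\le C\|u\|_\infty^{1-j/40}\|u^{(40)}\|_\infty^{j/40}$ we obtain
\[
|u^{(j)}|\le Cn^{j-10/3},\qquad|f^{(j)}|\le Cn^{j-3}e\qquad(j=0,1,2),
\]
where $e:=n^{-1/2}w+n^{-1/3}$. Note that $e\le C$ everywhere, and $e\le Cn^{-1/3}$ for $|t|\le\frac12$.

Let $h=H-\eps$ and $W=H^2+t^2$, so that $W\ge cn^{-2}$ and $|t|/W\le Cn$. Differentiating \eqref{eq:H},
\[
f'=Wh'+(t^2)'h,\qquad f''=Wh''+2Hh'^2+2(t^2)'h'+(t^2)''h .
\]
By \eqref{eq:h} we have $|h|\le Cn^{-3}e/W$. Since $|(t^2)'|\le2|t|$, the first identity gives $|h'|\le Cn^{-2}e/W$. Treating $|t|\le\frac12$ and $|t|\ge\frac12$ separately, we deduce that
\begin{equation}\label{eq:hder}
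|h|+|th'|\le Cn^{-4/3},\qquad|h'|\le Cn^{-1/3},\qquad Wh''=sY_n''+O(n^{-4/3})=O(n^{-1}).
\end{equation}

\textbf{Step 2: the curvature.} A solid of revolution is convex if and only if its section by a plane containing the axis is convex. Write $H=\sinh\zeta$. The section of $B_f$ is bounded by the positively oriented simple curve $z(\vartheta)=x_1+ix_3=\cosh(\zeta+i\vartheta)$. Its curvature has the sign of $\operatorname{Im}(z''/z')$. We have
\[
\frac{z''}{z'}=(\zeta'+i)\coth(\zeta+i\vartheta)+\frac{\zeta''}{\zeta'+i},\qquad\coth(\zeta+i\vartheta)=\frac{H\sqrt{1+H^2}-it\cos\vartheta}W .
\]
Hence, by \eqref{eq:hder},
\[
W\operatorname{Im}\frac{z''}{z'}=H\sqrt{1+H^2}-\zeta't\cos\vartheta-\frac{W\zeta''}{1+\zeta'^2}=\eps-sY_n''+O(n^{-4/3}).
\]

Let $\theta\in[0,\pi/2]$ be the angular distance to the nearest pole. By Lemma \ref{lem:leg}, the difference $\sqrt{2\pi}\,n^{-5/2}Y_n''-J_0''(n\theta)$ tends to zero uniformly where $n\theta$ is bounded. Both terms are also $O((n\theta)^{-1/2})$, so the convergence is uniform in all $\theta$. Therefore
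\[
W\operatorname{Im}\frac{z''}{z'}=\eps\big(1-aJ_0''(n\theta)+o(1)\big),
\]
uniformly in $\theta$ and in $|a|\le A_2$.

Since $J_0''(x)=-\frac1\pi\int_0^\pi\sin^2\phi\,\cos(x\sin\phi)\,d\phi$, the minimum of $J_0''$ is $J_0''(0)=-\frac12$. Its maximum is $1/a_*$. So for large $n$ the curvature is everywhere positive if $-2+\kappa\le a\le a_*-\kappa$. It is somewhere negative if $a\le-2-\kappa$ or $a\ge a_*+\kappa$.
\end{proof}

\subsection{Gaseous stars}

\begin{proof}[Proof of Corollary \ref{cor:gas}]
Fix $n$ so large that Proposition \ref{prop:slice} applies with $s=n^{-10/3}$ for all $\eps\in I_n$. In this proof $s$ has this value, and constants may depend on $n$. Let $Q\subset\R^3$ be the closed ball of radius $2$ centred at the origin. Let $\mathcal V$ be the set of symmetric $v\in C^1(Q)$ with $\|v\|_{C^1}\le\eta$, where $\eta>0$ is small.

\textbf{Step 1: an external potential.} For $v\in\mathcal V$ we replace $p$ by $p+v$ in \eqref{eq:F}. This adds the term $D_1v(H_f(\sigma),\sigma)$ to $N[f]$. The norm and the Lipschitz constant of this term are $O(\eta)$. For small $\eta$, the map \eqref{eq:map} is thus still a contraction of $X^{\delta_n}$ into itself.

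Its fixed point, and the number $\Theta_v(\eps)$ given by \eqref{eq:Theta}, are continuous in $(\eps,v)$. They differ from $f(\eps,s)$ and $\Theta(\eps,s)$ by $O(\eta)$. Let $H$, $B$ and $p$ correspond to this fixed point, and put
\[
\tilde p(\xi,\sigma):=(p+v)(\xi,\sigma)-(p+v)(H(\sigma),\sigma).
\]
We fix $\eta$ so small that the following three properties hold on $I_n\times\mathcal V$:
\begin{enumerate}
\item $\Theta_v(\eps^-)<0<\Theta_v(\eps^+)$.
\item The $2k$ strict inequalities in the proof of Proposition \ref{prop:slice} remain true.
\item $c(H-\xi)\le\tilde p\le C$ in $B$, which is possible by \eqref{eq:pos}.
\end{enumerate}

\textbf{Step 2: closing the loop.} Let $\rho:=\tilde p^{\,1/(\gamma-1)}\one_B$. By property 3, $\|\rho-\one_B\|_{L^4}\to0$ as $\gamma\to\infty$, uniformly in $(\eps,v)$. By dominated convergence, $\rho-\one_B\in L^4(Q)$ depends continuously on $(\eps,v)$. The operator $V$ is bounded from $L^4(Q)$ to $C^{1,1/4}(Q)$. Let $\Pi$ be the nearest point projection of $\R$ onto $I_n$. For all large $\gamma$, it follows that
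\[
(\eps,v)\longmapsto\big(\Pi(\eps-\Theta_v(\eps)),\ V[\rho-\one_B]\big)
\]
is a continuous map of the closed convex set $I_n\times\mathcal V$ into a compact subset of itself. By Schauder's theorem it has a fixed point.

Property 1 excludes $\eps=\eps^\pm$ at a fixed point, so $\Theta_v(\eps)=0$. Hence $p+v=0$ on $\pa B$, and in $B$ we have
\[
\rho^{\gamma-1}=\tilde p=p+v=V[\rho]+\tfrac12\lambda_\eps r^2-c_\eps .
\]
Thus $\rho$ is continuous and solves \eqref{eq:gas}. Property 3 shows that $\{\rho>0\}=B$ and that $\pa_\xi(p+v)<0$ on $\pa B$, so $\pa B$ is $C^1$. Property 2 gives the $k$ components.
\end{proof}

\appendix
\section{Auxiliary lemmas}\label{sec:app}

\begin{lemma}\label{lem:weights}
For $\sigma\in\Sp$ and $0<d_0\le\frac12$,
\begin{gather*}
\int_{d>d_0}\frac{w(\sigma')}{d^2}\,d\sigma'\le C\log\frac1{d_0}\;w(\sigma),\qquad\int_{d>d_0}\frac{(mw)(\sigma')}{d^2}\,d\sigma'\le C\log\frac1{d_0}\,\log n\;(mw)(\sigma),\\
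\int_{\Sp}\frac{(mw)(\sigma')}d\,d\sigma'\le C\,\frac{\log^2n}n .
\end{gather*}
\end{lemma}

\begin{proof}
Let $U_R=\{\sigma':d\le R\}$ for $0<R\le2$. We claim that
\begin{equation}\label{eq:caps}
\int_{U_R}w\le C\min\{R^{3/2},R^2w(\sigma)\},\qquad\int_{U_R}m\le C\min\Big\{R^2,\ \frac{R\log n}n,\ R^2m(\sigma)\log n\Big\}.
\end{equation}

The function $w^{-2}$ is $1$-Lipschitz. If $2R\le w(\sigma)^{-2}$, then $w\le Cw(\sigma)\le CR^{-1/2}$ on $U_R$. Otherwise $U_R\subset\{\sqrt{1-t'^2}\le3R\}$. The integral of $(1-t'^2)^{-1/4}$ over this set is at most $CR^{3/2}\le CR^2w(\sigma)$. This proves the bound for $w$.

The first bound for $m$ holds because $m\le1$. For the second, the region $|t'|\ge\frac12$ contributes at most $CR^2/n$. Each parallel with $|t'|\le\frac12$ meets $U_R$ in an arc of length at most $CR$, and $\int_{-1}^1m\,dt\le Cn^{-1}\log n$. For the third, note that $1/(nm)=1/n+|t|$ is $1$-Lipschitz. If $2R\le1/(nm(\sigma))$, then $m\le2m(\sigma)$ on $U_R$. Otherwise the third bound follows from the second.

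We now split the integrals into dyadic shells $R/2<d\le R$. Only $O(\log(1/d_0))$ shells meet $\{d>d_0\}$, and $mw$ is comparable to $m+w/n$ by \eqref{eq:weights}. So \eqref{eq:caps} gives the first two estimates. The last integral is bounded by
\[
C\sum_{R\text{ dyadic}}\Big(\min\Big\{R,\frac{\log n}n\Big\}+\frac{R^{1/2}}n\Big)\le C\,\frac{\log^2n}n .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:leg}
For all $\ell\ge0$ and $j\ge0$,
\[
|Y_\ell|\le C(1-t^2)^{-1/4},\qquad|Y_\ell|\le C(1+\ell/n)^{1/2}w,\qquad|\nabla^jY_n|\le C_jn^jw .
\]
Moreover, as $n\to\infty$, the function $\sqrt{2\pi/n}\,Y_n$ evaluated at $t=\cos(x/n)$ converges to $J_0(x)$ locally uniformly in $x$, together with all its $x$-derivatives.
\end{lemma}

\begin{proof}
The first bound follows from Bernstein's inequality $(1-t^2)^{1/4}|P_\ell(t)|\le(2/\pi\ell)^{1/2}$ for $\ell\ge1$ \cite[Theorem 7.3.3]{Sze}. It implies the second bound where $\sqrt{1-t^2}\ge1/n$. Elsewhere $w\ge(n/2)^{1/2}$, and we use $|P_\ell|\le1$.

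The third bound follows from the second and from interior estimates for $-\Delta_{\Sp}Y_n=n(n+1)Y_n$ on caps of radius $\frac1{2n}$, where $w$ varies by a bounded factor.

Finally, the Mehler--Heine formula \cite[Theorem 8.1.1]{Sze} states that $P_n(\cos(x/n))\to J_0(x)$ uniformly on bounded subsets of $\mathbb C$. The derivatives converge by Cauchy's formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} M.~Ansorg, A.~Kleinw\"achter, and R.~Meinel. Uniformly rotating axisymmetric fluid configurations bifurcating from highly flattened Maclaurin spheroids. {\em Mon. Not. R. Astron. Soc.}, 339:515--523, 2003.

\bibitem{AB} J.~F.~G. Auchmuty and R.~Beals. Variational solutions of some nonlinear free boundary problems. {\em Arch. Ration. Mech. Anal.}, 43:255--271, 1971.

\bibitem{Bar} J.~M. Bardeen. A reexamination of the post-Newtonian Maclaurin spheroids. {\em Astrophys. J.}, 167:425--446, 1971.

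\bibitem{CG} G.~Castro-L\'opez and J.~G\'omez-Serrano. Existence of analytic non-convex V-states. arXiv:2411.12958, 2024.

\bibitem{Cha} S.~Chandrasekhar. {\em Ellipsoidal Figures of Equilibrium}. Yale University Press, 1969.

\bibitem{Dys} F.~W. Dyson. The potential of an anchor ring. {\em Philos. Trans. R. Soc. Lond. A}, 184:43--95, 1893.

\bibitem{EHS} Y.~Eriguchi, I.~Hachisu, and D.~Sugimoto. Dumb-bell-shape equilibria and mass-shedding pear-shape of selfgravitating incompressible fluid. {\em Prog. Theor. Phys.}, 67:1068--1075, 1982.

\bibitem{ES} Y.~Eriguchi and D.~Sugimoto. Another equilibrium sequence of self-gravitating and rotating incompressible fluid. {\em Prog. Theor. Phys.}, 65:1870--1875, 1981.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. {\em Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem{GW} M.~Gr\"uter and K.-O. Widman. The Green function for uniformly elliptic equations. {\em Manuscripta Math.}, 37:303--342, 1982.

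\bibitem{HMW} Z.~Hassainia, N.~Masmoudi, and M.~H. Wheeler. Global bifurcation of rotating vortex patches. {\em Comm. Pure Appl. Math.}, 73:1933--1980, 2020.

\bibitem{HTZ} D.~Huang, J.~Tong, and X.~Zheng. Uniformly rotating vortex patches with 90-degree corners. arXiv:2608.13134, 2026.

\bibitem{JM} J.~Jang and T.~Makino. On slowly rotating axisymmetric solutions of the Euler--Poisson equations. {\em Arch. Ration. Mech. Anal.}, 225:873--900, 2017.

\bibitem{KNS} D.~Kinderlehrer, L.~Nirenberg, and J.~Spruck. Regularity in elliptic free boundary problems I. {\em J. Analyse Math.}, 34:86--119, 1978.

\bibitem{LS} J.~Leray and J.~Schauder. Topologie et \'equations fonctionnelles. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 51:45--78, 1934.

\bibitem{Li} Y.~Y. Li. On uniformly rotating stars. {\em Arch. Ration. Mech. Anal.}, 115:367--393, 1991.

\bibitem{Lic} L.~Lichtenstein. {\em Gleichgewichtsfiguren rotierender Fl\"ussigkeiten}. Springer, 1933.

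\bibitem{Lya} A.~M. Lyapunov. {\em Sur les figures d'\'equilibre peu diff\'erentes des ellipso\"\i des d'une masse liquide homog\`ene dou\'ee d'un mouvement de rotation}, I--IV. St.~Petersburg, 1906--1914.

\bibitem{McC} R.~J. McCann. Stable rotating binary stars and fluid in a tube. {\em Houston J. Math.}, 32:603--631, 2006.

\bibitem{Poi} H.~Poincar\'e. Sur l'\'equilibre d'une masse fluide anim\'ee d'un mouvement de rotation. {\em Acta Math.}, 7:259--380, 1885.

\bibitem{SW} W.~A. Strauss and Y.~Wu. Rapidly rotating stars. {\em Comm. Math. Phys.}, 368:701--721, 2019.

\bibitem{Sze} G.~Szeg\H{o}. {\em Orthogonal Polynomials}, 4th edition. American Mathematical Society, 1975.

\bibitem{WW} E.~T. Whittaker and G.~N. Watson. {\em A Course of Modern Analysis}, 4th edition. Cambridge University Press, 1927.

\end{thebibliography}

\end{document}
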